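# One can hear the Weil–Petersson class: the Polyakov–Alvarez formula at optimal regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Polyakov–Alvarez formula for rough conformal metrics, as an identity in $(-\infty,+\infty]$. The determinant of the Laplacian is nonzero exactly when the conformal factor has finite Dirichlet energy. As a consequence, the Dirichlet spectrum of an arbitrary Jordan domain determines whether its boundary is a Weil–Petersson curve. We extend Wang's determinant formula for the Loewner energy to all rectifiable curves, prove that isospectral sets are compact in the energy norm, and compute the determinant of every curvilinear polygon from its uniformization.

## 1. Introduction

Let $M$ be a compact connected surface with Euler characteristic $\chi$. Put $b=1$ if $\partial M=\varnothing$ and $b=0$ otherwise. Laplacians $\Delta$ are nonnegative and carry Dirichlet conditions, and $-\log\det\Delta_g=\zeta_g'(0)$. For smooth metrics $g=e^{2\sigma}g_0$ with areas $A$ and $A_0$, the Polyakov–Alvarez formula [Po, Al, OPS1] states that $\zeta'_g(0)=\zeta'_{g_0}(0)+P(\sigma)$, where

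$$P(\sigma)=\frac1{12\pi}\int_M|\nabla\sigma|^2+\frac1{6\pi}\int_MK_0\sigma+\frac1{6\pi}\int_{\partial M}k_0\sigma+\frac N{4\pi}-b\log\frac A{A_0}.\tag{1}$$

Here $K_0,k_0$ are the Gauss and geodesic curvatures of $g_0$, $N=\int_{\partial M}\partial_n\sigma$, and integrals refer to $g_0$.

The natural domain of (1) is $W^{1,2}$. The best results I know cover much smaller classes.

- Aldana–Kirsten–Rowlett [AKR] and Krusell [Kr] treat curvilinear polygons with $\sigma$ smooth up to the corners, so the angles cannot change.
- Kalvin treats isolated conical points [Ka1] and geodesic polygons of constant curvature [Ka2].
- Park–Pfeffer–Sheffield [PPS] prove a Brownian loop version for Lipschitz $\sigma$ on closed surfaces. They ask about $W^{1,2}$ and about boundaries.
- Wang [W1] expresses the Loewner energy of a smooth Jordan curve through determinants. Smoothness is assumed so that the determinants are defined; see also [W2].

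The curves of finite Loewner energy are the *Weil–Petersson curves*: the Jordan curves whose Riemann map $f$ satisfies $f''/f'\in L^2(\mathbb D)$ [TT, W1]. They need not be $C^1$. They have many characterizations [Bi, W2], but to my knowledge none by the Laplace spectrum. In that direction, it is known that one can hear corners among piecewise smooth domains [LR], and that Lipschitz domains have a two-term heat trace expansion [Br].

### Results

Let $\Omega\subset\mathbb C$ be bounded and simply connected, with area $A$, heat trace $Z(t)$ and Riemann map $f:\mathbb D\to\Omega$. Let $L=\sup_r\int_{|z|=r}|f'||dz|$ be its perimeter, with slits counted twice. Write $\gamma_E$ for Euler's constant.

**Theorem 1.** (a) Suppose $L<\infty$, and set
$$R(t)=Z(t)-\frac A{4\pi t}+\frac L{8\sqrt{\pi t}}-\frac16 .$$
Then $-Ce^{-c/t}\le R(t)=o(t^{-1/2})$ as $t\to0$, and in $(-\infty,+\infty]$,
$$\int_0^\infty\Big(R(t)+\tfrac16\mathbf 1_{t>1}\Big)\frac{dt}t+\frac{\gamma_E}6=\zeta_{\mathbb D}'(0)+\frac1{12\pi}\int_{\mathbb D}\Big|\frac{f''}{f'}\Big|^2+\frac13\log|f'(0)|.\tag{2}$$

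(b) With no assumption on $\partial\Omega$, we have $f''/f'\in L^2(\mathbb D)$ if and only if there are constants $c_1,c_2$ such that
$$\int_0^1\Big|Z(t)-\frac{c_1}t-\frac{c_2}{\sqrt t}-\frac16\Big|\frac{dt}t<\infty .$$
In particular, the spectrum of a Jordan domain determines whether its boundary is Weil–Petersson.

The left side of (2) is the usual heat trace expression for $\zeta_\Omega'(0)$.

Theorem 1 rests on a result for general surfaces. Every conformal class contains a smooth *cylindrical* metric, meaning one equal to $dx^2+dy^2$ on a collar $\mathcal C=\partial M\times[0,y_0]$. Call $g$ *admissible* if $g=e^{2\sigma}g_0$ with $g_0$ cylindrical, and the following hold.

- **(A1)** $\sigma$ and $V=e^{2\sigma}$ lie in $L^1(M)$, and $V\log_+V\in L^1_{\rm loc}(M^\circ)$.
- **(A2)** $\sigma$ is $C^2$ on $\{0<y\le y_0\}$ and $\nabla^2\sigma:=\sigma_{xx}+\sigma_{yy}\in L^1(\mathcal C)$. As $y\to0$, the function $u=ye^\sigma$ tends to $0$ uniformly, and $\ell(y)=\int e^{\sigma}dx$ tends to a finite limit $L$.

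Then $N=-\lim_{y\to0}\int\sigma_y\,dx$ exists. On closed surfaces (A2) is void and $L=N=0$.

The domains of Theorem 1(a) are admissible. Indeed, in the coordinate $z=e^{i(x+iy)}$ we have $e^\sigma=|zf'(z)|$, and $f'$ lies in the Hardy space $H^1$. They remain admissible for any ambient metric $e^{2\varphi}|dw|^2$ with $\varphi$ smooth near $\overline\Omega$.

Let $\lambda_n$ be the nonzero eigenvalues of $\Delta_g$, that is, the nonzero min–max values of $\int|\nabla\phi|^2/\int V\phi^2$ on $C_c^\infty(M^\circ)$. Put
$$D(\lambda)=\sum_n\big[\log(1+\lambda/\lambda_n)-\lambda/\lambda_n\big].$$
Let $p_t(z)=p_t(z,z)$ be the heat kernel of $g_0$ on the diagonal, and let $G$ be its Green operator. Define
$$m_0(z)=\int_0^\infty\Big(p_t(z)-\frac b{A_0}-\frac{\mathbf 1_{t<1}}{4\pi t}\Big)dt,\qquad B=\frac{(1-\gamma_E)A}{4\pi}-\int_M\Big(m_0+\frac\sigma{2\pi}\Big)V+\frac bA\int_MV\,GV .$$
Set $P(\sigma)=+\infty$ when $\sigma\notin W^{1,2}(M)$.

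**Theorem 2.** For admissible $g$, both $D(\lambda)$ and $B$ are finite, and
$$D(\lambda)=-\frac A{4\pi}\lambda\log\lambda+B\lambda-\frac L4\sqrt\lambda+\Big(\frac\chi6-b\Big)\log\lambda+\mathcal E(\lambda),\tag{3}$$
where
$$\lim_{\lambda\to\infty}\mathcal E(\lambda)=\zeta'_{g_0}(0)+P(\sigma)\in(-\infty,+\infty].$$
If $\sigma\in W^{1,2}$, then $\zeta_g$ continues meromorphically to $\operatorname{Re}s>0$, and
$$\zeta_g(s)=\frac\chi6-b+s\big(\zeta'_{g_0}(0)+P(\sigma)\big)+o(s)\qquad(s\downarrow0).$$
If $M$ is closed, then $\mathcal E(\lambda)=o(\lambda)$ in all cases, so the spectrum determines whether $\sigma\in W^{1,2}$.

We therefore write $-\log\det\Delta_g=\lim\mathcal E$. By the classical formula and Green's identity, $\zeta'_{g_0}(0)+P(\sigma)$ is unchanged when $g_0$ is replaced by any smooth conformal metric, cylindrical or not.

Theorem 2 answers the two questions from [PPS] for the zeta and Fredholm regularizations. Their sharp cutoff in loop duration is covered here only for planar domains, by Theorem 1.

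**Corollary 3.** Give the sphere a smooth conformal metric. Let $\Gamma$ be a rectifiable Jordan curve with complementary components $\Omega,\Omega^*$, and let $D_1,D_2$ be the two sides of a circle. Then the Loewner energy satisfies, in $[0,\infty]$,
$$I^L(\Gamma)=12\log\frac{\det\Delta_{D_1}\det\Delta_{D_2}}{\det\Delta_{\Omega}\det\Delta_{\Omega^*}} .$$

**Corollary 4.** Suppose $f''/f'\in L^2$, and let $\Omega_n$ be bounded simply connected domains isospectral to $\Omega$. After rigid motions and passage to a subsequence, they have Riemann maps $f_n$ such that $\log f_n'$ converges in $W^{1,2}(\mathbb D)$. The limit domain is isospectral to $\Omega$.

Finally, let $(M,g)$ be a curvilinear polygonal domain in the sense of [Kr]. Thus the sides are smooth, the metric is smooth up to the corners in isothermal charts, and the angles $\pi\alpha_j$ are arbitrary positive numbers. Write $g=e^{2\sigma}g_0$, where $g_0$ is smooth and has *no corners*. Let $M_\rho$ be the set of points at $g$-distance more than $\rho$ from the corners. Define $P^{\rm ren}$ by replacing the Dirichlet integral in (1) with
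$$\lim_{\rho\to0}\Big[\int_{M_\rho}|\nabla\sigma|^2-\pi\sum_j\frac{(\alpha_j-1)^2}{\alpha_j}\log\frac1\rho\Big].$$

**Theorem 5.** We have $\zeta_g'(0)=\zeta'_{g_0}(0)+P^{\rm ren}(\sigma)+\sum_jC(\alpha_j)$, where
$$C(\alpha)=\frac{\zeta_\alpha'(0)-\zeta_1'(0)}2-\frac{(\alpha-1)^2\log2}{12\alpha}+\frac{\alpha-1}3-\frac{\log\alpha}6$$
and $\zeta_\alpha(s)=\sum_{m\ge1,\,n\ge0}\big[(\frac m\alpha+n)(\frac m\alpha+n+1)\big]^{-s}$.

This gives the relation between the determinant and the renormalized Dirichlet energy that Johansson and Viklund ask for in [JV, §1.2].

**Method.** We do not differentiate along a family of metrics. Instead we write $\mathcal E(\lambda)$ as explicit terms plus two *nonnegative* defects.

The first defect is the gap in Jensen's inequality along Brownian loops, which is the gap in the Golden–Thompson–Symanzik inequality. A related freezing of the conformal factor is used in [PPS]. We analyse this gap as a nonlocal energy in the sense of Bourgain–Brezis–Mironescu [BBM]. The second defect is the gap in a form of Kulikov's inequality for Hardy spaces [Ku].

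## 2. The boundary defect

In Sections 2–4, $g$ is admissible and $g_0$ is cylindrical with boundary length $L_0$. Put
$$\mathcal A(\varepsilon)=\int_{\mathcal C\cap\{u\ge\varepsilon\}}\frac{dx\,dy}{y^2},\qquad Q(\varepsilon)=\frac1\varepsilon\int_{\mathcal C\cap\{u<\varepsilon\}}u|\nabla\sigma|^2\ \ge0 .$$

**Lemma 6.** $Q$ is finite, and
$$\mathcal A(\varepsilon)=\frac L\varepsilon-Q(\varepsilon)-N-\frac{L_0}{y_0}+e(\varepsilon),$$
where $e$ is bounded on $(0,\infty)$ and $e(0+)=0$.

*Proof.* Take $\varepsilon<\min_{y=y_0}u$. The vector field $X=\min(u,\varepsilon)(\nabla\sigma-\nabla\log y)$ is locally Lipschitz. Since $\nabla u=u(\nabla\sigma+\nabla\log y)$, almost everywhere
$$\operatorname{div}X=\mathbf 1_{u<\varepsilon}\,u|\nabla\sigma|^2+\mathbf 1_{u\ge\varepsilon}\,\varepsilon y^{-2}+\min(u,\varepsilon)\nabla^2\sigma .$$

Integrate over $\{\eta<y<y_0\}$. For small $\eta$, the outward flux through $y=\eta$ is $\ell(\eta)-\eta\ell'(\eta)$. By the mean value theorem, this tends to $L$ along some sequence $\eta\to0$. Dividing by $\varepsilon$ gives
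$$Q(\varepsilon)+\mathcal A(\varepsilon)=\frac L\varepsilon-\frac{L_0}{y_0}+\int_{y=y_0}\sigma_y\,dx-\int_{\mathcal C}\min(u/\varepsilon,1)\nabla^2\sigma .$$
The last two terms together are bounded and tend to $-N$. In particular $\int_{\mathcal C}u|\nabla\sigma|^2<\infty$, so $e$ is also bounded for larger $\varepsilon$. ∎

Since $u$ is bounded and $\mathcal A(\varepsilon)\le C/\varepsilon$,
$$\int_{\mathcal C}V(1+|\log u|)=\int_{\mathcal C}u^2(1+|\log u|)\,y^{-2}<\infty.\tag{4}$$

Define the increasing function
$$h(v)=\frac1{4\pi}\int_0^\infty e^{-1/\tau}(1-e^{-v^2\tau})\frac{d\tau}{\tau^2}.$$
It satisfies $h(0)=0$, $h(\infty)=\frac1{4\pi}$ and $\int_0^\infty h'(v)v^{-1}dv=\int_0^\infty h(v)v^{-2}dv=\frac14$. The layer-cake formula and Lemma 6 give
$$-\int_{\mathcal C}\frac{h(\sqrt\lambda\,u)}{y^2}=-\frac L4\sqrt\lambda+\frac{N+L_0/y_0}{4\pi}+\widetilde Q(\lambda)+o(1),\tag{5}$$
where $\widetilde Q(\lambda)=\int_0^\infty h'(v)\,Q(v/\sqrt\lambda)\,dv\ge0$.

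If $\sigma\in W^{1,2}$, then $Q(\varepsilon)\le\int_{\mathcal C\cap\{u<\varepsilon\}}|\nabla\sigma|^2$, so $\widetilde Q(\lambda)\to0$.

## 3. Decomposition of the determinant

Write $\Delta=\Delta_{g_0}$. Let $\widehat M$ be the double of $M$, or $M$ itself if $M$ is closed, and let $\hat p_t$ be its heat kernel. We use the following notation.

- $\mathbb E$ is expectation for the Brownian bridge $\omega$ on $\widehat M$, with generator $-\Delta$, duration $t$ and root $z$.
- $I$ is the indicator that $\omega$ stays in $M^\circ$.
- $\langle\cdot\rangle$ and $\operatorname{Var}$ are the mean and variance with respect to a uniform time on the loop.

The Chapman–Kolmogorov identity gives, for $\phi\ge0$,
$$\int_M\hat p_t\,\mathbb E[I\langle\phi(\omega)\rangle]=\int_Mp_t\,\phi.\tag{6}$$

With $Y=\lambda tV(\omega)$, define the Jensen gap and its integrals:
$$\delta=\langle e^{-Y}\rangle-e^{-\langle Y\rangle}\in[0,1],\qquad j_\lambda(z)=\int_0^\infty\hat p_t(z)\,\mathbb E[I\delta]\frac{dt}t,\qquad J(\lambda)=\int_Mj_\lambda .$$

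**Proposition 7.** There is a constant $c_0$, depending only on $g_0$ and the collar, such that
$$\mathcal E(\lambda)=J(\lambda)+\widetilde Q(\lambda)+\frac1{6\pi}\int_MK_0\sigma+\frac N{4\pi}-b\log\frac A{A_0}+c_0+o(1).\tag{7}$$

*Proof.* **Step 1: the local term.** The heat kernel expansion on $\widehat M$ and the reflection principle give
$$p_t(z)=\frac{1-\mathbf 1_{\mathcal C}\,e^{-y^2/t}}{4\pi t}+\frac{K_0}{12\pi}\mathbf 1_{t<1}+\frac b{A_0}\mathbf 1_{t>1}+r_t(z),\qquad|r_t|\le C\min(t,t^{-1}).$$
Hence $m_0+\sigma/2\pi=\frac1{2\pi}\log u+O(1)$ on $\mathcal C$. So $B$ is finite by (A1) and (4). For its last term, use $V\log(1/d)\le V\log_+V+1/d$.

For $a>0$ put
$$\Theta(z,a)=\int_0^\infty\Big\{p_t(1-e^{-at})-at\Big(p_t-\frac b{A_0}\Big)-\frac b{A_0}\mathbf 1_{t>1}\Big\}\frac{dt}t .$$
Let $E_1(a)=\int_1^\infty e^{-at}dt/t$, so that $E_1(a)\le\log(1+1/a)$. Direct integration gives
$$\begin{aligned}\Theta(z,a)={}&\frac a{4\pi}(1-\gamma_E-\log a)-am_0-\mathbf 1_{\mathcal C}\frac{h(y\sqrt a)}{y^2}+\frac{K_0}{12\pi}\big(\log a+\gamma_E+E_1(a)\big)\\&-\frac b{A_0}E_1(a)+\int_0^\infty r_t(1-e^{-at})\frac{dt}t .\end{aligned}\tag{8}$$

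By (A1), (4) and (5), $\Theta(z,\lambda V(z))$ is integrable over $M$. Since $\sigma\in L^1$, we have $\int_ME_1(\lambda V)\to0$. The integral of the last term in (8) tends to a constant independent of $\sigma$.

**Step 2: an exact identity.** Define
$$F(\lambda)=\int_0^\infty\Big\{\int_M\hat p_t\,\mathbb E[I(1-e^{-\langle Y\rangle})]-\lambda t\int_MV\Big(p_t-\frac b{A_0}\Big)-b\mathbf 1_{t>1}\Big\}\frac{dt}t .$$
By (6),
$$F(\lambda)=J(\lambda)+\int_M\Theta(z,\lambda V).\tag{9}$$

All integrals here converge absolutely. For $t>1$, use $\delta\le\langle e^{-Y}\rangle$. For $t<1$, use $\delta\le\langle\Psi(Y)\rangle$, where $\Psi(x)=e^{-x}-1+x\ge0$. In this range the integrand of $\Theta$ is $-p_t\Psi(at)+abt/A_0$, so Step 1 gives the required integrability.

We claim that
$$F(\lambda)=D(\lambda)+b\Big(\log\frac{\lambda A}{A_0}+\gamma_E-\frac\lambda A\int_MV\,GV\Big).\tag{10}$$

First let $V$ be bounded, and put $v=\sqrt V$. By the Feynman–Kac formula, the first term in braces is $\operatorname{Tr}(e^{-t\Delta}-e^{-t(\Delta+\lambda V)})$. Therefore
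$$F'(\lambda)=\operatorname{Tr}(S_\lambda-T),\qquad S_\lambda=v(\Delta+\lambda V)^{-1}v,\quad T=vGv .$$
The differentiated integral converges in trace norm, by Duhamel's formula for small $t$ and exponential decay for large $t$.

Let $\Pi$ be the orthogonal projection onto $v$ if $b=1$, and let $\Pi=0$ otherwise. By the Birman–Schwinger principle, $T'=(1-\Pi)T(1-\Pi)$ has nonzero eigenvalues $1/\lambda_n$. Moreover
$$S_\lambda=\Pi/\lambda+T'(1+\lambda T')^{-1}.$$
To check this, note that $S_\lambda v=v/\lambda$ when $b=1$. If $\Pi q=0$, then $\phi=(\Delta+\lambda V)^{-1}vq$ solves $\Delta\phi=v(q-\lambda S_\lambda q)$, which gives $S_\lambda q=T'(q-\lambda S_\lambda q)$.

Thus $F'=D'+b/\lambda-\operatorname{Tr}\Pi T$, which is the derivative of (10). To fix the constant, let $\lambda\to0$. If $b=0$, both sides tend to zero. If $b=1$, the lowest eigenvalue $\mu_0$ of $\Delta+\lambda V$ satisfies $\mu_0\sim\lambda A/A_0$. It contributes
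$$\int_0^\infty(1-e^{-t\mu_0}-\mathbf 1_{t>1})\frac{dt}t=\log\mu_0+\gamma_E,$$
and the rest tends to zero. This proves (10) for bounded $V$.

In general, apply (10) to $\min(V,k)$ and let $k\to\infty$. The min–max values decrease to $\lambda_n$, so the sums $D$ converge monotonically. For $t<1$ the integrand of $F$ is $-\int\hat p_t\mathbb E[I\Psi(\langle Y\rangle)]+b\lambda tA/A_0$, and monotone convergence applies to each term. For $t>1$, and for $\int V\,GV$ when $b=1$, dominated convergence applies. So (10) holds and $D$ is finite.

Combining (5), (8), (9), (10) and $\int_MK_0=2\pi\chi$ gives (7). ∎

## 4. The Jensen gap and the proof of Theorem 2

**Proposition 8.** If $\sigma\in W^{1,2}(M)$, then $j_\lambda\to\frac1{12\pi}|\nabla\sigma|^2$ in $L^1(M)$.

*Proof.* Extend $\sigma$ evenly to $\widehat M$. By (6) and $\delta\le\langle e^{-Y}\rangle$, any range $t>t_1$ contributes at most $C\int E_1(\lambda t_1V)=o(1)$ to $J$. So we restrict to $t<t_1$, with $t_1$ small.

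**Step 1: a moment bound.** Let $B_k=B(z,2^k\sqrt t)$, replaced by $\widehat M$ once the radius exceeds a fixed small constant. Write $\operatorname{av}_k$ for the average over $B_k$. Set
$$a_t=\lambda t\,e^{2\operatorname{av}_0\sigma},\qquad\xi=2(\sigma-\operatorname{av}_0\sigma),$$
so that $Y=a_te^{\xi(\omega)}$. Let $\mu=(\mathcal M|\nabla\sigma|^{8/5})^{5/8}$, where $\mathcal M$ is the Hardy–Littlewood maximal operator. Then $\mu\in L^2$. We claim that
$$\mathbb E\langle|\xi|^me^{5|\xi|}\rangle\le C\big(\sqrt t\,\mu(z)\big)^m,\qquad m=2,3.\tag{11}$$

By the Gaussian heat kernel bounds, the position of the loop at a uniform time has density
$$\frac1{\hat p_t(z)}\int_0^1\hat p_{\theta t}(z,w)\,\hat p_{(1-\theta)t}(z,w)\,d\theta\le\frac CtE_1\Big(\frac{c\,d(z,w)^2}t\Big).\tag{12}$$
Cauchy–Schwarz on $B_0$ and on each $B_k\setminus B_{k-1}$ gives
$$\mathbb E\langle|\phi(\omega)|\rangle\le C\sum_{k\ge0}e^{-c4^k}(\operatorname{av}_k\phi^2)^{1/2}.\tag{13}$$

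The Poincaré inequality bounds $|\operatorname{av}_k\sigma-\operatorname{av}_{k-1}\sigma|$ both by $C2^k\sqrt t\,\mu(z)$ and by $C\|\nabla\sigma\|_{L^2(B_k)}$. The Sobolev–Poincaré and Trudinger inequalities then give
$$(\operatorname{av}_k|\xi|^8)^{1/8}\le C2^k\sqrt t\,\mu(z),\qquad\operatorname{av}_ke^{40|\xi|}\le C^{k+1}.$$
Hölder's inequality and (13) prove (11).

**Step 2: domination.** Put $\mathcal B(Y,a)=e^{-Y}-e^{-a}+e^{-a}(Y-a)\ge0$. For every $a>0$,
$$\delta=\langle\mathcal B(Y,a)\rangle-\mathcal B(\langle Y\rangle,a).$$
By Taylor's formula,
$$\mathcal B(ae^\xi,a)\le\tfrac12a^2\xi^2e^{2|\xi|}\exp(-ae^{-|\xi|})\le C\min(a^2,a^{-1})\,\xi^2e^{5|\xi|}.$$
Together with (11), this gives
$$\hat p_t\,\mathbb E\delta\le C\mu(z)^2\min(a_t^2,a_t^{-1}).\tag{14}$$

The energy of $\sigma$ on small balls is uniformly small. So if $t_1$ is small, then $a_{4t}\ge2a_t$ for all $z$ and all $t<t_1$. Summing geometric series in (14) bounds the contribution of $t<t_1$ to $j_\lambda$ by $C\mu^2\in L^1$, uniformly in $\lambda$.

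**Step 3: the pointwise limit.** At almost every $z\in M^\circ$ we have $\mu(z)<\infty$, and $\sigma$ is differentiable at $z$ in the $L^4$ sense [EG, §6.1]. Fix such a $z$ and fix $\tau=\lambda t$. As $\lambda\to\infty$, $a_t\to a:=\tau V(z)$.

Taylor's formula gives
$$\delta=\tfrac12a_t^2e^{-a_t}\operatorname{Var}\xi+O_\tau\big(\langle|\xi|^3e^{3|\xi|}\rangle\big).$$
By (11), the error has expectation $O(t^{3/2})$. By (13) and $L^4$-differentiability, replacing $\sigma$ by its linearization at $z$ changes $\mathbb E\operatorname{Var}\xi$ by $o(t)$.

The rescaled bridge converges to the Euclidean bridge, with uniform Gaussian tails. Each coordinate of the Euclidean bridge has $\mathbb E\operatorname{Var}=t/6$. Hence
$$\mathbb E\operatorname{Var}\xi=\tfrac23t|\nabla\sigma(z)|^2+o(t).$$
Since $\mathbb E(1-I)=O(e^{-c/t})$, we obtain
$$\hat p_t\,\mathbb E[I\delta]\to\frac{a^2e^{-a}}{12\pi}|\nabla\sigma(z)|^2 .$$

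At this $z$ we have $a_t\asymp\tau$, so (14) allows integration against $d\tau/\tau$. As $\int_0^\infty a^2e^{-a}\,da/a=1$, the pointwise limit is $|\nabla\sigma(z)|^2/12\pi$. Dominated convergence and Step 2 finish the proof. ∎

**Proposition 9.** If $\liminf_{\lambda\to\infty}J(\lambda)<\infty$, then $\sigma\in W^{1,2}(M)$.

*Proof.* Jensen's inequality gives $e^{-\langle Y\rangle}\le\langle e^{-Y/2}\rangle^2$. Thus $\delta\ge\operatorname{Var}\phi_\tau(\omega)$, where $\phi_\tau=e^{-\tau V/2}$ and $\tau=\lambda t$. By Chapman–Kolmogorov,
$$\int_M\hat p_t\,\mathbb E[I\operatorname{Var}\phi]=\frac12\int_0^1\!\!\iint p_{\theta t}(z,w)\,p_{(1-\theta)t}(z,w)\,(\phi(z)-\phi(w))^2\,dz\,dw\,d\theta .$$

Fix a finite atlas of $\widehat M$, and let $U\Subset M^\circ$ be a smooth domain in one chart. For small $t$, the right side is at least
$$ct^{-2}\iint_{U\times U,\ |z-w|<\sqrt t}(\phi(z)-\phi(w))^2,$$
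with $c$ independent of $U$. By [BBM], as $t\to0$ this converges to a fixed positive multiple of $\int_U|\nabla\phi|^2$, understood as $+\infty$ if $\phi\notin W^{1,2}(U)$. Fatou's lemma therefore gives
$$\int_0^\infty\int_M|\nabla\phi_\tau|^2\,\frac{d\tau}\tau\le C\liminf J<\infty .$$

The truncation $\sigma_k=\max(-k,\min(\sigma,k))$ is a Lipschitz function of $\phi_\tau$, so it lies in $W^{1,2}$. On $\{|\sigma|<k\}$ we have $|\nabla\phi_\tau|^2=(\tau V)^2e^{-\tau V}|\nabla\sigma_k|^2$. Integrating in $\tau$ bounds $\int|\nabla\sigma_k|^2$ uniformly in $k$. Since $\sigma\in L^1$, it follows that $\sigma\in W^{1,2}$. ∎

*Proof of Theorem 2.* We know that $\widetilde Q\ge0$ always, and that $\widetilde Q\to0$ when $\sigma\in W^{1,2}$. Propositions 7–9 therefore give $\mathcal E(\lambda)\to c_0+P(\sigma)$ in all cases.

Suppose the limit is finite. For $1<\operatorname{Re}s<2$,
$$\zeta_g(s)=\frac{s\sin\pi s}\pi\int_0^\infty D(\lambda)\lambda^{-s-1}d\lambda .\tag{15}$$
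Inserting (3) for $\lambda>1$ continues $\zeta_g$ to $\operatorname{Re}s>0$. It also gives, as $s\downarrow0$,
$$\zeta_g(s)=\frac\chi6-b+s^2\int_1^\infty\mathcal E(\lambda)\lambda^{-s-1}d\lambda+O(s^2)=\frac\chi6-b+s\lim\mathcal E+o(s).$$
Taking $\sigma=0$ shows that $c_0=\zeta'_{g_0}(0)$.

It remains to show that $J=o(\lambda)$ on closed surfaces. The range $t>1$ contributes $o(1)$. The range $t<1$ contributes at most $C\lambda\int_0^\lambda(\int_M\mathbb E\delta)\,\tau^{-2}d\tau$, where $t=\tau/\lambda$. For fixed $\tau$,
$$\int_M\mathbb E\delta\le2\tau\int_M\mathbb E\langle|V(\omega)-V(z)|\rangle\to0,$$
by (6) and approximation of $V$ in $L^1$ by continuous functions. Also $\int_M\mathbb E\delta\le C\min(1,\int_M\Psi(\tau V))$, which is integrable against $\tau^{-2}d\tau$ by (A1). Dominated convergence applies. ∎

## 5. Proof of Theorem 1

Let $\omega$ now be a planar bridge of duration $t$ rooted at $0$. Then
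$$4\pi t\,Z(t)=\mathbb E\,|\{w:w+\omega\subset\Omega\}|.$$
This is at most $A$, and it tends to $A$ as $t\to0$.

**Step 1: the lower bound on $R$.** We use Hadwiger's containment argument; see [Sa]. Let $dm$ be Haar measure on rigid motions, with rotations of total mass one. Let $U$ be an analytic Jordan domain and $K$ a convex polygon. The formulas of Blaschke and Poincaré state that
$$\int\chi(U\cap mK)\,dm=|U|+|K|+\frac{|\partial U||\partial K|}{2\pi},\qquad\int\#(\partial U\cap m\partial K)\,dm=\frac{2|\partial U||\partial K|}\pi .$$
If the boundaries cross transversally in $n>0$ points, then $\chi(U\cap mK)\le n/2$. Hence
$$\int\big(\mathbf 1_{mK\subset U}+\mathbf 1_{mK\supset U}\big)\,dm\ge|U|+|K|-\frac{|\partial U||\partial K|}{2\pi}.$$

The second indicator integrates to at most $|K|\mathbf 1_{\operatorname{diam}K\ge\operatorname{diam}U}$. With this substitution, approximation extends the inequality to all convex $K$. Using $U=f(r\mathbb D)$ extends it to $\Omega$.

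Take $K$ to be the convex hull of $\omega$. Its law is rotation invariant, and $\mathbb E|\partial K|=\pi\sqrt{\pi t}$ and $\mathbb E|K|=2\pi t/3$ [Go, MCR]. Goldman [Go] already relates this hull to heat traces. Taking expectations gives
$$R(t)\ge-\frac1{4\pi t}\mathbb E\big[|K|;\ \operatorname{diam}K\ge\operatorname{diam}\Omega\big]\ge-Ce^{-c/t}.\tag{16}$$

**Step 2: formula (2).** Define $m_\Omega$ like $m_0$, using the heat kernel of $\Omega$. Up to a universal constant, each is the regular part of the Green function on the diagonal. Conformal invariance of the Green function gives $m_\Omega\circ f=m_0+\sigma/2\pi$.

Since $D(\lambda)=-\int_0^\infty Z(t)\Psi(\lambda t)\,dt/t$, the computation behind (8) gives
$$D(\lambda)=-\frac A{4\pi}\lambda\log\lambda+B\lambda+\int_0^\infty\Big(Z(t)-\frac A{4\pi t}\Big)(1-e^{-\lambda t})\frac{dt}t .$$
The integral converges absolutely, by (16) and $Z\le A/4\pi t$. Comparing with (3),
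$$\mathcal E(\lambda)=\int_0^\infty\Big(R(t)+\tfrac16\mathbf 1_{t>1}\Big)(1-e^{-\lambda t})\frac{dt}t+\frac{\gamma_E}6+o(1).$$

By (16), the negative part of $R+\frac16\mathbf 1_{t>1}$ is integrable against $dt/t$. Monotone convergence and Theorem 2, with the flat disc as reference metric, give (2).

If $f''/f'\in L^2$, then $L<\infty$ by the Lebedev–Milin inequality. So (2) and (16) prove the forward implication in (b).

**Step 3: $R=o(t^{-1/2})$ when $L<\infty$.** Put
$$X(t)=\sqrt t\Big(\frac A{4\pi t}-Z(t)\Big)=\frac1{4\pi\sqrt t}\int_\Omega\mathbb P(w+\omega\not\subset\Omega)\,dw .$$
For almost every $\theta$, $f'$ has a finite nonzero nontangential limit at $e^{i\theta}$. Fix such a $\theta$, fix $y>0$, and let $w_t=f((1-\sqrt t\,y)e^{i\theta})$.

By Carathéodory's kernel theorem [Pom], the domains $(\Omega-w_t)/\sqrt t$ converge to a half-plane. Its edge lies at distance $d=y|f'(e^{i\theta})|$ from $0$. Every point of the edge is a limit of boundary points of these domains.

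A bridge of unit duration hits the edge with probability $e^{-d^2}$. Almost surely it then makes a closed loop around the hitting point. By simple connectivity, it leaves the rescaled domain for all small $t$. Fatou's lemma gives
$$\liminf_{t\to0}X(t)\ge\frac1{4\pi}\int_0^{2\pi}\!\!\int_0^\infty|f'(e^{i\theta})|^2e^{-y^2|f'(e^{i\theta})|^2}dy\,d\theta=\frac L{8\sqrt\pi}.$$
Together with (16), this completes (a).

**Step 4: the converse in (b).** The hypothesis forces $c_1=A/4\pi$, and $X(t)\to-c_2$ along some sequence $t\to0$.

With probability at least $c$, the bridge surrounds the disc of radius $\sqrt t$ about its root. Hence, along this sequence,
$$|\{w\in\Omega:\operatorname{dist}(w,\partial\Omega)\le\sqrt t\}|\le C\sqrt t .$$

Consider the closed grid squares of side $\sqrt t/4$ contained in $\Omega$. Let $\Omega_t$ be the component containing $f(0)$ of the interior of their union. It is simply connected. Its boundary squares lie in the layer above, so its perimeter is bounded uniformly.

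By the kernel theorem, the normalized Riemann maps of $\Omega_t$ converge locally uniformly to $f$. Thus $L<\infty$. Step 3 now gives $c_2=-L/(8\sqrt\pi)$. The left side of (2) is therefore finite, and $f''/f'\in L^2$. ∎

## 6. Proofs of the corollaries

*Proof of Corollary 3.* We may assume $\infty\in\Omega^*$. If $\Gamma$ is not Weil–Petersson, both sides are $+\infty$ by Theorem 2.

Otherwise, let $\Gamma_r=f(r\,\partial\mathbb D)$. The identity holds for $\Gamma_r$ by [W1, Theorem 7.3], and $I^L(\Gamma_r)\to I^L(\Gamma)$ by [VW, Corollary 1.5].

Pull the metrics on both sides of $\Gamma_r$ back to the flat disc. The flux terms $N$ equal minus the total curvatures of the two sides, so they converge. By Theorem 2, it suffices to show that both conformal factors converge in $W^{1,2}(\mathbb D)$. For the interior this is continuity of dilations.

The normalized exterior maps $F_r$ converge locally uniformly to the exterior map $F$ of $\Gamma$. By [W1, Theorem 1.4],
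$$I^L(\Gamma)=\frac1\pi\int_{\mathbb D}\Big|\frac{f''}{f'}\Big|^2+\frac1\pi\int_{|z|>1}\Big|\frac{F''}{F'}\Big|^2+4\log\Big|\frac{f'(0)}{F'(\infty)}\Big| ,$$
and likewise for $\Gamma_r$. So the energies of $\log|F_r'(1/z)|$ converge, and these functions converge in $W^{1,2}$.

If the ambient metric is $e^{2\varphi}|dw|^2$, the rest of the conformal factor is $\varphi(F_r(1/z))-2\log|z|$. It converges smoothly on compact subsets of $\mathbb D$. Its energy on $\{1-\eta<|z|<1\}$ is at most $C\eta$ plus $C$ times the area of the image of this annulus. That bound tends to $0$ as $r\to1$ and then $\eta\to0$. ∎

*Proof of Corollary 4.* By Theorem 1, all the $\Omega_n$ have the same perimeter $L$. Writing $\sigma_n=\log|f_n'|$, they also have the same finite value of
$$\sigma_n(0)+\frac1{4\pi}\int_{\mathbb D}|\nabla\sigma_n|^2.\tag{17}$$

Following Osgood–Phillips–Sarnak, precompose with a disc automorphism so that $\int e^{\sigma_n}e^{i\theta}d\theta=0$. Their inequality [OPS2, Wi] then states that
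$$\log\frac L{2\pi}\le\sigma_n(0)+\frac1{8\pi}\int_{\mathbb D}|\nabla\sigma_n|^2 .$$
Comparing with (17) shows that $\sigma_n$ is bounded in $W^{1,2}$.

Normalize so that $f_n(0)=0$ and $f_n'(0)>0$. Along a subsequence, $f_n\to f_\infty$ locally uniformly, $f_\infty$ is univalent, and $\sigma_n\rightharpoonup\sigma_\infty$ weakly. Trudinger's inequality gives $e^{2\sigma_n}\to e^{2\sigma_\infty}$ in $L^2$. Since $W_0^{1,2}\subset L^4$, the eigenvalues converge.

Thus $f_\infty(\mathbb D)$ is isospectral to $\Omega$. By Theorem 1 it has the same value of (17). So the Dirichlet norms converge, and the convergence is strong. ∎

## 7. Proof of Theorem 5

Take $g_0$ cylindrical. Fix a corner, put $\beta=\alpha-1$, and centre the coordinate $z=x+iy$ there.

**Step 1: the conformal factor.** For $0<\eta<\min(\alpha,1)$,
$$\sigma=\beta\log|z|+\psi,\qquad|\nabla\psi|\le C|z|^{\eta-1}.\tag{18}$$

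To see this, let $f$ be the conformal map from a half-disc into the isothermal corner chart. The boundary of the image of $f^{1/\alpha}$ is $C^{1,\eta}$ near $0$. By the Kellogg–Warschawski theorem [Pom], $\Phi=\log(f'/z^\beta)$ is $C^\eta$ up to the boundary.

On each real half-axis, $\partial_x\operatorname{Im}\Phi=k(f(x))|x|^\beta e^{\operatorname{Re}\Phi}$, where $k$ is the Euclidean curvature of the side. Schauder estimates on half-annuli give $|\Phi'|\le C|z|^{\eta-1}$. The smooth conformal factor of the chart contributes $O(|z|^{\alpha-1})$ to $\nabla\psi$. This proves (18).

Since $g$ has bounded curvature, (18) shows that $g$ is admissible. So (7) holds with $c_0=\zeta'_{g_0}(0)$. It remains to evaluate $\widetilde Q$ and $J$.

**Step 2: the boundary defect.** Away from the corners, the contribution to $Q(\varepsilon)$ tends to zero. Near a corner, substitute $z=rw$ with $r^\alpha e^{\psi(0)}=\varepsilon$, and put $U=|w|^\beta\operatorname{Im}w$.

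The integrand is dominated by the integrable function $CU\mathbf 1_{U<C}|w|^{-2}$. It converges almost everywhere to $\beta^2U\mathbf 1_{U<1}|w|^{-2}$. Hence $\widetilde Q(\lambda)$ tends to a sum of constants, each depending only on one angle.

**Step 3: localization of $J$.** Loops whose diameter is bounded below contribute $o(1)$ to $J$. Indeed, those with $t<1$ have finite total mass and $\delta\to0$ boundedly, while the range $t>1$ was treated in Section 4. So Proposition 8 applies away from the corners.

Near a corner, we may compute $j_\lambda$ in the upper half-plane, with $\psi$ extended to a bounded function on $\mathbb C$ that is even in $y$. Absorb $e^{2\psi(0)}$ into $\lambda$, so that $\psi(0)=0$. For a root $z=se^{i\theta}$ with $s$ small, put
$$r=\lambda^{-1/(2\alpha)},\qquad\Lambda=\lambda s^{2\alpha}=(s/r)^{2\alpha}.$$
We claim that for some $\kappa>0$,
$$\Big|s^2j_\lambda(z)-\frac{\beta^2}{12\pi}\mathbf 1_{\Lambda>1}\Big|\le C(\sin\theta)^{-1/2}\min(\Lambda,\Lambda^{-1})^\kappa+Cs^\eta.\tag{19}$$
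Let $d=\sup|\omega-z|$. We separate two kinds of loops.

*Loops with $d\ge s/2$.* These have probability at most $Ce^{-cs^2/t}$. By (12), $\mathbb E\langle|\omega|^q\rangle\le C\max(s,\sqrt t)^q$ for each $q>-2$.

Put $\nu=1/(1+\alpha)$. We have both $\delta\le\langle Y\rangle^\nu$ and $\delta\le\langle Y^{-\nu}\rangle$. With $t=s^2\tau$, it follows that
$$\mathbb E\delta\le C\big[\min(\Lambda,\Lambda^{-1})\max(\tau^{-1},\tau^\alpha)\big]^\nu .$$
Since $\delta\le1$, Cauchy–Schwarz bounds the contribution of these loops to $s^2j_\lambda$ by
$$C\min(\Lambda,\Lambda^{-1})^{\nu/2}\int_0^\infty e^{-c/\tau}\max(\tau^{-1},\tau^\alpha)^{\nu/2}\frac{d\tau}{\tau^2}.$$
This integral is finite.

*Loops with $d<s/2$.* Write $Y=ae^\xi$, where $a=\lambda tV(z)\asymp\Lambda t/s^2$ and $|\xi|\le Cd/s$. Then $\delta\le Ca^2e^{-ca}d^2/s^2$. For $\Lambda\le1$, this contributes $O(\Lambda)$ to $s^2j_\lambda$.

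For $\Lambda>1$, Taylor's formula and (18) give
$$\delta=2\beta^2a^2e^{-a}\operatorname{Var}\Big(\frac{z\cdot\omega}{s^2}\Big)+O\Big(a^2e^{-ca}\Big[\frac{d^3}{s^3}+s^\eta\frac{d^2}{s^2}\Big]\Big).$$
In the main term we may drop the restriction $d<s/2$, at the cost of another error of the displayed form. We may also drop $I$. Since $I=0$ forces $d\ge s\sin\theta$, this costs at most $Ca^2e^{-a}(d/s)^{5/2}(\sin\theta)^{-1/2}$.

Now take expectations, use $\mathbb Ed^k\le Ct^{k/2}$, and integrate against $s^2dt/(4\pi t^2)$. The main term gives $\beta^2/12\pi$. The errors give $O(\Lambda^{-1/4}(\sin\theta)^{-1/2}+s^\eta)$. This proves (19).

**Step 4: summation.** Fix $w$. By Brownian scaling and the same majorants, $r^2j_\lambda(rw)$ converges to its value for $\psi=0$ and $\lambda=1$. That value depends only on $\alpha$ and $w$.

Integrate (19) against $dz/s^2$ over $|z|<s_0$. Let $\lambda\to\infty$, using dominated convergence, and then let $s_0\to0$. Restoring $\psi(0)$ and summing over the corners $z_j$ gives
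$$J(\lambda)=\frac1{12\pi}\int_{M\setminus\bigcup_jB(z_j,r_j)}|\nabla\sigma|^2+\sum_jc(\alpha_j)+o(1),\qquad e^{\psi_j(0)}r_j^{\alpha_j}=\lambda^{-1/2}.$$

The circle $|z-z_j|=r_j$ lies at $g$-distance $(1+o(1))/(\alpha_j\sqrt\lambda)$ from the corner. So (7) becomes
$$\mathcal E(\lambda)=\sum_j\frac{(\alpha_j-1)^2}{24\alpha_j}\log\lambda+\zeta'_{g_0}(0)+P^{\rm ren}(\sigma)+\sum_jC(\alpha_j)+o(1),$$
for some universal function $C$. By (15), the constant term is $\zeta_g'(0)$.

**Step 5: the constant.** The spherical lune of angle $\pi\alpha$ has two corners, and separation of variables shows that its zeta function is $\zeta_\alpha$. On the strip $\mathbb R\times(0,\pi)$ its metric is $\alpha^2\cosh^{-2}(\alpha x)(dx^2+dy^2)$.

Take the hemisphere $\alpha=1$ as reference, so that $\sigma=\log(\alpha\cosh x/\cosh\alpha x)$. Then $k_0=0$, $N=-2\pi\beta$, and
$$\frac1{12\pi}\int_{|x|<T}\big(|\nabla\sigma|^2+2K_0\sigma\big)=\frac{\beta^2T-\beta+2\log\alpha}6+o(1).$$
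The cutoff $|x|=T$ corresponds to $\rho\sim2e^{-\alpha T}$. Hence
$$P^{\rm ren}=\frac{\beta^2\log2}{6\alpha}-\frac{2\beta}3+\frac{\log\alpha}3 .$$
Solving $\zeta_\alpha'(0)=\zeta_1'(0)+P^{\rm ren}+2C(\alpha)$ gives the stated constant. ∎

*Numerical check.* For the unit square, Theorem 5 and the Schwarz–Christoffel map give $\zeta'(0)=0.6102\ldots$. This agrees with the known value $-\log(\eta(i)/\sqrt2)$, where $\eta$ is Dedekind's function.
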